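\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\gt}{\widetilde g}
\newcommand{\Gt}{\widetilde\Gamma}
\newcommand{\Bs}{\mathsf B}
\newcommand{\Bt}{\widetilde{\mathsf B}}
\newcommand{\Cs}{\mathsf C}
\newcommand{\Ss}{\mathsf S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Lg}{\mathcal L^{\rm g}}
\newcommand{\Le}{\mathcal L^{\rm e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

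\begin{document}

\title{\textbf{Nonlinear stability of universes filled with an elastic solid}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Einstein equations on the three-torus, without cosmological constant and without symmetry, coupled to a scale-invariant elastic solid with pressure-to-density ratio $w$. Such solids are used as models of inflation and of dark energy. First, we prove that the flat Friedmann solution is \emph{nonlinearly asymptotically stable} for every $-1<w<0$, whether the expansion is accelerated, linear, or decelerated. Nearby solutions are future geodesically complete and converge to the unperturbed spacetime itself. Second, we prove that this range is \emph{sharp}: the solution is nonlinearly unstable for $w>0$, and the decay estimate fails for $w=0$. The results cover all isotropic solids of this type with positive subluminal sound speeds, in particular the continuum models of frozen networks of domain walls and cosmic strings.
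\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Elastic solids in cosmology}

\paragraph{The stability problem.}
A perfect fluid with pressure $w\rho$ and $w<0$ has an imaginary sound speed. A solid can sustain such a pressure, because its resistance to shear restores hyperbolicity. On this ground Bucher and Spergel~\cite{BS} proposed that the dark sector may be a solid, such as a frozen network of cosmic strings ($w=-1/3$) or domain walls ($w=-2/3$). Gruzinov~\cite{Gr} and Endlich, Nicolis, and Wang~\cite{ENW} used solids with $w$ close to $-1$ to drive inflation. To our knowledge, the stability of these universes has been examined only for linearized or spatially homogeneous perturbations. We settle here the nonlinear problem.

\paragraph{The field equations.}
Let $\T$ be a flat three-torus, with its measure normalized to one. Following Carter and Quintana~\cite{CQ}, a solid in a spacetime $(\mathcal M,g)$ is described by a \emph{configuration map} $f:\mathcal M\to\T$ of rank three with timelike fibers. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. The energy density is $\rho=W(\Bs)$, where $\Bs^{AB}=g^{\mu\nu}\del_\mu f^A\del_\nu f^B$. With $W_{AB}=\del W/\del\Bs^{AB}$, the \emph{Einstein--elastic equations} read
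\be\label{eq:EE}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=T_{\mu\nu}:=2W_{AB}\,\del_\mu f^A\del_\nu f^B-Wg_{\mu\nu},
\qquad \nabla^\mu(W_{AB}\nabla_\mu f^B)=0 .
\ee

\paragraph{Constitutive assumptions.}
We fix $w>-1$ and put
\[
\gamma=\tfrac32(1+w),\qquad \beta=\gamma-1=\tfrac12(1+3w).
\]
We write $e^\circ$ for the trace-free part of a symmetric matrix $e$, and $b\odot k=\frac12(b\otimes k+k\otimes b)$.
\begin{itemize}
\item[(H-1)] \emph{Scale invariance}: $W$ is smooth on a conical neighborhood of the identity $I$ and is homogeneous of degree $\gamma$.
\item[(H-2)] \emph{Isotropic reference stress}: $W(I)=3$ and $DW(I)=\gamma I$.
\end{itemize}
The value $3$ is a choice of units. The \emph{shear tensor} $\Ss$, a self-adjoint map on trace-free symmetric matrices, and the \emph{elasticity tensor} $\Cs$ are defined by
\be\label{eq:SC}
\frac{d^2}{ds^2}\Big|_{s=0}W(\exp(se^\circ))=\gamma\,e^\circ:\Ss e^\circ,\qquad \Cs e=w(\tr e)I+2\Ss e^\circ .
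\ee
\begin{itemize}
\item[(H-3)] \emph{Rigidity}: the least eigenvalue of $\Ss$ satisfies $S_{\min}>\max(0,-3w/4)$.
\item[(H-4)] \emph{Subluminal sound}: $\Cs(b\odot k):(b\odot k)<|b|^2|k|^2$ for all nonzero $b,k\in\mathbb R^3$.
\end{itemize}
Taking $b=k$ shows that $w<1$, that is, $\beta<2$. For an isotropic solid, $\Ss$ is multiplication by the squared transverse sound speed $c_\perp^2$, and the squared longitudinal speed is $c_\parallel^2=w+\frac43c_\perp^2$. Conditions (H-3)--(H-4) then say exactly that $c_\perp^2$ and $c_\parallel^2$ lie in $(0,1)$.

\paragraph{The Friedmann solution.}
Let $\mathbf m$ be the Minkowski metric. The equations~\eqref{eq:EE} have the solution
\be\label{eq:FL}
\mathring g=a(x^0)^2\,\mathbf m,\qquad \mathring f(x^0,x)=x,\qquad a'=a^{1-\beta},\quad a(0)=1,
\ee
with density $3a^{-2\gamma}$ and pressure $w\rho$. We denote by $\mathcal M_+$ its future half $\{1\le a<\infty\}\times\T$. In proper time, $a$ is proportional to $t^{1/\gamma}$. The expansion is accelerated for $\beta<0$, linear for $\beta=0$, and decelerated for $\beta>0$.

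\subsection{Stability and instability}

\paragraph{Initial data sets.}
An \emph{initial data set} on $\T$ consists of a smooth Riemannian metric $\bar g$, a second fundamental form $K$, a configuration $f_0=\mathrm{id}+\xi_0$ with $\xi_0$ periodic, and its derivative $f_1$ along the future unit normal $\mathbf n$, all smooth and subject to the constraints
\be\label{eq:constraints}
R(\bar g)+(\tr K)^2-|K|^2=2T(\mathbf n,\mathbf n),\qquad \dv K-d\tr K=T(\mathbf n,\cdot).
\ee
Its distance from the data of~\eqref{eq:FL} is
\[
d_N=\|\bar g-I\|_{H^{N+1}}+\|K-I\|_{H^N}+\|\nabla\xi_0\|_{H^N}+\|f_1\|_{H^N}.
\]
Such data are abundant. Take $\xi_0=\nabla\phi$ with $\phi$ of mean zero, and add a constant multiple $c\bar g$ to $K$. The linearization of the constraints in $(\phi,c,f_1)$ is then $(12c-4\gamma\Delta\phi,-2\gamma f_1)$, which is invertible. Hence every smooth pair $(\bar g,K)$ close to $(I,I)$ can be completed in this way.

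\paragraph{A geometric measure of the perturbation.}
Let $u$ be the future unit vector in $\ker df$, let $n=\sqrt{\det\Bs}$ be the particle density, and put $H=\sqrt{\rho/3}$. With norms taken in the Riemannian metric $g+2u^\flat\otimes u^\flat$, we define
\be\label{eq:D}
\Dc=|n^{-2/3}\Bs-I|+n^{-2/3}\big|H^{-1}d\Bs-2\Bs\otimes u^\flat\big|
+\big|H^{-1}\nabla u^\flat-g-u^\flat\otimes u^\flat\big|+H^{-2}|\mathrm{Weyl}| .
\ee
This scalar is independent of coordinates and vanishes for~\eqref{eq:FL}. It controls the strain and, in Hubble units, the density gradient, the shear, vorticity, and acceleration of the flow, and the Weyl curvature.

\begin{theorem}[Nonlinear asymptotic stability for negative pressure]\label{thm:stab}
Assume {\rm(H-1)--(H-4)} with $-1<w<0$. There exist an integer $N\ge3$ and constants $\eps_0,\lambda,C>0$, depending only on $W$ and $\T$, such that every initial data set with $d_N\le\eps\le\eps_0$ has a smooth globally hyperbolic future development with the following properties.
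\begin{itemize}
\item[(i)] \emph{Completeness.} All causal geodesics are future complete.
\item[(ii)] \emph{Convergence.} The development can be identified with $\mathcal M_+$ in such a way that $f=\mathring f$ and
\be\label{eq:main}
|a^{-2}g_{\mu\nu}-\mathbf m_{\mu\nu}|+\Dc\le C\eps\,a^{-\lambda}.
\ee
\end{itemize}
When $w\ge-1/3$, one can take $N=3$.
\end{theorem}

The limit in~\eqref{eq:main} does not depend on the data. This is so even for accelerated expansion, where distant observers lose causal contact.

\begin{theorem}[Sharpness of the threshold]\label{thm:inst}
Assume {\rm(H-1)--(H-4)} with $w\ge0$. There exist constants $c,C,\delta,\tau_0>0$ and a family of initial data sets, indexed by small $\eps>0$ and satisfying $d_N\le C_N\eps$ for every $N$, with the following property. Define $\tau_\eps$ by $\eps\int_0^{\tau_\eps}e^{3w\tau}d\tau=\delta$. The data have a smooth development on $\{0\le\log a\le\tau_\eps\}\times\T$, where $1/2\le na^3\le2$, and
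\be\label{eq:inst}
c\,\eps\,a^{3w}\le\max_\T\Dc\le C\eps\,a^{3w},\qquad \tau_0\le\log a\le\tau_\eps .
\ee
\begin{itemize}
\item[(i)] If $w>0$, then $\Dc$ reaches the value $3wc\delta$, however small $\eps$ is.
\item[(ii)] If $w=0$, no bound $\Dc\le C\eps n^{\lambda/3}$ with $\lambda>0$ holds uniformly along this family.
\end{itemize}
\end{theorem}

For $w=0$ we prove only that the decay estimate fails. We make no claim on shock formation.

\paragraph{Examples.}
Every admissible pair $(w,c_\perp^2)$ is realized by $W=3n^{1+w}\big(\tr\Bs/(3n^{2/3})\big)^{\gamma c_\perp^2}$. Isotropic networks of walls and strings, whose energy is their area or length, correspond to
\[
W_{\rm wall}=\frac3{4\pi}\int_{\mathbb S^2}(\omega\cdot\Bs\,\omega)^{1/2}d\omega,\qquad
W_{\rm string}=\frac3{4\pi}\int_{\mathbb S^2}(\omega\cdot\operatorname{cof}\Bs\,\omega)^{1/2}d\omega .
\]

\begin{corollary}[Defect networks and subdominant terms]\label{cor}
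\begin{itemize}
\item[(i)] Theorem~\ref{thm:stab} applies to $W_{\rm wall}$ and $W_{\rm string}$.
\item[(ii)] Let $W$ be as in Theorem~\ref{thm:stab}, and let $W_1$ be smooth on the same cone and homogeneous of degree $\gamma_1>\gamma$, for instance the rest-mass density $n$. The conclusions of that theorem hold for the law $W+zW_1$ whenever $d_N+|z|\le\eps\le\eps_0$, with $N$ and the constants depending also on $W_1$.
\end{itemize}
\end{corollary}

\subsection{Related results in the literature}

\paragraph{Elastic cosmologies.}
The linear perturbation theory is developed in~\cite{BS,BM,ENW}. Battye, Carter, Chachoua, and Moss~\cite{BCCM} computed the sound speeds of the two networks and verified the isotropic form of (H-3). Homogeneous anisotropic solutions were studied by Calogero and Heinzle~\cite{CH} and by Bartolo, Matarrese, Peloso, and Ricciardone~\cite{BMPR}. The use of minors to convexify an elastic energy and symmetrize the equations goes back to Ball~\cite{Ball} and Qin~\cite{Qin}. For relativistic solids, see Beig and Schmidt~\cite{BeS} and LeFloch~\cite{LeF}.

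\paragraph{Other matter models.}
For accelerated expansion, nonlinear stability was proved by Friedrich~\cite{Fr} in vacuum, by Ringstr\"om~\cite{Rin} for scalar fields, and by Rodnianski and Speck~\cite{RS} and Oliynyk~\cite{Ol} for fluids with a positive cosmological constant. There the rescaled spatial metric has, in general, an inhomogeneous limit. For decelerated expansion on the torus, the closest results are those of Bernhardt~\cite{Be} for scalar fields and of Bernhardt, Fajman, and Wyatt~\cite{BFW} for polytropic fluids. Their limit is a flat metric that depends on the data. For fluids on a fixed background, Fajman, Maliborski, Ofner, Oliynyk, and Wyatt~\cite{FMOOW,FOOW} identified a critical curve separating stability from shock formation. Extended formally to negative pressure, that curve predicts our threshold $w=0$.

\paragraph{Techniques.}
Our gauge is the conformal wave gauge of~\cite{Ol}, adapted to power-law expansion. Corrected energies for damped waves go back to Choquet-Bruhat and Moncrief~\cite{CBM}. They are combined with a separate treatment of spatial means in~\cite{FOOW,Be,BFW}, and the gauge condition is used to control the means in~\cite{Be}. Our correction also removes the linear coupling between gravitational and elastic waves, by a normal form in the spirit of Shatah~\cite{Sh}. For accelerated expansion we let a high norm grow and then interpolate, as in~\cite{FRS}.

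\subsection{Outline of this paper}

\begin{itemize}
\item Section~\ref{sec:2} reduces~\eqref{eq:EE} to a symmetric hyperbolic system in which time enters only through one factor in front of the spatial derivatives.
\item Section~\ref{sec:3} locates the modes that satisfy the gauge condition and constructs Lyapunov norms for the low frequencies.
\item Section~\ref{sec:4} determines the exact damping rate of the high frequencies.
\item Section~\ref{sec:5} combines these estimates to prove the results above.
\end{itemize}

\section{A first-order formulation of the Einstein--elastic equations}\label{sec:2}

\subsection{The equations in a conformal wave gauge}

\paragraph{The unknowns.}
We use $\tau=\log a$ as time and put $\ell=a^\beta=e^{\beta\tau}$, so that $\del_\tau=\ell\del_0$ and $\del_0\ell=\beta$. We write
\[
g=a^2\gt,\qquad \gt=\mathbf m+h,\qquad f=x+\xi,\qquad \Bt=a^2\Bs,
\]
and take as unknowns
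\be\label{eq:U}
U=(h,p,\psi),\qquad p_\mu=\ell\,\del_\mu h,\qquad \psi_\mu=\del_\mu\xi .
\ee
The spatial parts are $p_{\rm sp}=(p_j)$ and $\psi_{\rm sp}=(\psi_j^A)$. From now on $\nabla$, $\dv$, and $\Delta$ are the flat spatial operators. In the equations of this section, $O(|U|^2)$ denotes a smooth function of $U$ alone that vanishes to second order at $0$. The linearized \emph{strain} and \emph{velocity} are
\[
e_{ij}=\tfrac12(h_{ij}-\psi_i^j-\psi_j^i),\qquad v_i=h_{0i}-\psi_0^i .
\]
We have $\Bt=I-2e+O(|U|^2)$. Homogeneity gives $D^2W(I)[I]=\gamma\beta I$, and~\eqref{eq:SC} gives $D^2W(I)[e^\circ]=\gamma(\Ss e^\circ-e^\circ)$. Therefore
\be\label{eq:Wlin}
W(\Bt)=3-2\gamma\tr e+O(|U|^2),\qquad DW(\Bt)=\gamma\big((1-\tr e)I+2e-\Cs e\big)+O(|U|^2).
\ee

\paragraph{The metric equations.}
With $\Gt_\alpha=\gt^{\mu\nu}(\del_\mu h_{\nu\alpha}-\frac12\del_\alpha h_{\mu\nu})$, the gauge condition is the vanishing of
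\[
Z_\alpha=\Gt_\alpha-2\ell^{-1}h_{0\alpha}.
\]
Observe that $\ell Z=\mathcal Z(U)$ is a smooth function of $U$. Raising the index with $\gt$ gives $\Gt^0=Z^0+2\ell^{-1}(1+\gt^{00})$. The conformal transformation law of the Ricci tensor then reads
\be\label{eq:conf}
R_{\mu\nu}=\widetilde R_{\mu\nu}+2\ell^{-1}\Gt^0_{\mu\nu}
+\ell^{-2}\big(2\gamma\delta^0_\mu\delta^0_\nu+(2+\beta\gt^{00})\gt_{\mu\nu}\big)+\ell^{-1}Z^0\gt_{\mu\nu}.
\ee
We replace the Einstein equations by the \emph{reduced equations}
\be\label{eq:red}
R_{\mu\nu}-\widetilde\nabla_{(\mu}Z_{\nu)}-\ell^{-1}Z^0\gt_{\mu\nu}
=\ell^{-2}\big(2W_{AB}(\Bt)\del_\mu f^A\del_\nu f^B-\beta W(\Bt)\gt_{\mu\nu}\big).
\ee
By (H-1), the right-hand side is $T_{\mu\nu}-\frac12(\tr_gT)g_{\mu\nu}$. Up to terms $\ell^{-2}O(|U|^2)$, one has
\begin{align*}
\widetilde R_{\mu\nu}-\widetilde\nabla_{(\mu}Z_{\nu)}
&=-\tfrac12\widehat\Box h_{\mu\nu}+2\ell^{-1}\del_{(\mu}h_{\nu)0}-2\beta\ell^{-2}\delta^0_{(\mu}h_{\nu)0},\\
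2\ell^{-1}\Gt^0_{\mu\nu}&=\ell^{-1}\del_0h_{\mu\nu}-2\ell^{-1}\del_{(\mu}h_{\nu)0},
\end{align*}
where $\widehat\Box=\gt^{\mu\nu}\del_\mu\del_\nu$. The terms $\del_{(\mu}h_{\nu)0}$ cancel. Inserting~\eqref{eq:Wlin} and $\gt^{00}=-1-h_{00}+O(|U|^2)$, we find that all components obey the same damped wave equation,
\be\label{eq:wave}
-\ell^2\widehat\Box h+2\ell\,\del_0h=\Lg(h,\psi)+O(|U|^2),
\ee
with the linear source
\be\label{eq:Lg}
\begin{aligned}
\Lg_{00}&=-2(2+\beta)h_{00}-4\gamma\beta\tr e,\qquad \Lg_{0i}=2\beta h_{0i}-4\gamma v_i,\\
\Lg_{ij}&=\big(2\beta h_{00}-4\gamma(1-\beta)\tr e\big)\delta_{ij}-4\gamma(\Cs e)_{ij}.
\end{aligned}
\ee

\paragraph{The material equations.}
By (H-1), the second equation in~\eqref{eq:EE} is $\del_\mu(a^{2-2\beta}\mathcal P^\mu)=0$, that is,
\be\label{eq:mat}
\ell\,\del_\mu\mathcal P^\mu+2(1-\beta)\mathcal P^0=0,\qquad
\mathcal P_A^\mu=\gamma^{-1}|\det\gt|^{1/2}\,\gt^{\mu\nu}W_{AB}(\Bt)\,\del_\nu f^B .
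\ee
Using~\eqref{eq:Wlin}, we obtain
\be\label{eq:Plin}
\mathcal P^0=v+O(|U|^2),\qquad
\mathcal P_A^j=(1-\tfrac12h_{00})\delta_A^j-(\Cs e)_{Aj}+(\psi_l^l\delta_A^j-\psi_A^j)+O(|U|^2).
\ee
The term $\psi_l^l\delta_A^j-\psi_A^j$ is divergence free in the index $j$.

\subsection{Symmetrization by the quadratic minors}

\paragraph{A positive energy.}
For $w<0$ the bulk modulus is negative, so $\Cs$ is not positive. We correct this with the sum of the principal quadratic minors of $\psi_{\rm sp}$. Put $J^{ij}_{AB}=\delta^i_A\delta^j_B-\delta^i_B\delta^j_A$, and $J^{\mu\nu}=0$ if $\mu$ or $\nu$ is zero. By (H-3) we can fix $\kappa$ with $\max(0,-3w/2)<\kappa<2S_{\min}$. We define
\[
M^{\mu\nu}_{AB}(U)=\frac{\del\mathcal P_A^\mu}{\del\psi_\nu^B}+(\kappa-1)J^{\mu\nu}_{AB}.
\]
The added term does not change the equations, since $J^{ij}\del_i\del_j\xi=0$. Moreover $M^{\mu\nu}_{AB}=M^{\nu\mu}_{BA}$, because $2\gamma\mathcal P$ is the gradient of $|\det\gt|^{1/2}W(\Bt)$ with respect to $\psi$. By~\eqref{eq:Plin}, $M^{00}(0)=-I$ and $M^{0j}(0)=0$. For a matrix $X$ with symmetric part $X^{\rm s}$, trace-free symmetric part $X^\circ$, and skew part $X^{\rm a}$,
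\be\label{eq:pos}
\begin{aligned}
M^{ij}_{AB}(0)X_i^AX_j^B&=\Cs X^{\rm s}:X^{\rm s}+\kappa\big((\tr X)^2-\tr(X^2)\big)\\
&\ge\kappa|X^{\rm a}|^2+(2S_{\min}-\kappa)|X^\circ|^2+(w+\tfrac23\kappa)(\tr X)^2\ge c|X|^2 .
\end{aligned}
\ee

\paragraph{The first-order system.}
Equations~\eqref{eq:wave} and~\eqref{eq:mat} become
\be\label{eq:sys}
\begin{aligned}
\del_\tau h&=p_0,\\
-\gt^{00}\del_\tau p_0-\ell\,(2\gt^{0j}\del_jp_0+\gt^{ij}\del_ip_j)&=-(2-\beta)p_0+\Lg(h,\psi)+O(|U|^2),\\
\gt^{ij}(\del_\tau p_j-\ell\,\del_jp_0)&=\beta\,\gt^{ij}p_j,\\
-M^{00}\del_\tau\psi_0-\ell\big((M^{0j}+M^{j0})\del_j\psi_0+M^{ij}\del_i\psi_j\big)&=-2(1-\beta)\psi_0+\Le(h,p)+O(|U|^2),\\
M^{ij}(\del_\tau\psi_j-\ell\,\del_j\psi_0)&=0,
\end{aligned}
\ee
where $\Le$ is linear. We write this system in the two equivalent forms
\be\label{eq:abs}
\mathsf A^0(U)\del_\tau U+\ell\,\mathsf A^j(U)\del_jU=F(U),\qquad
\del_\tau U+\ell\,\mathcal A^j(U)\del_jU=G(U).
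\ee
The matrices $\mathsf A^\mu$ are symmetric and block diagonal with respect to $(h,p,\psi)$, and $F(0)=0$. By~\eqref{eq:pos}, $\mathsf A^0$ is uniformly positive definite on a small ball $\mathcal U$ about $0$. All solutions below take their values in $\mathcal U$. Smooth data give a unique smooth local solution, which continues as long as $U$ stays in a compact subset of $\mathcal U$ and $\nabla U$ stays bounded~\cite[Chapter~2]{Maj}.

\paragraph{Return to the geometric equations.}
Given an initial data set, we prescribe at $\tau=0$
\[
h_{0\mu}=0,\quad h_{ij}=\bar g_{ij}-\delta_{ij},\quad \del_0h_{ij}=2(K_{ij}-\bar g_{ij}),\quad \xi=\xi_0,\quad \del_0\xi=f_1,
\]
and we determine $\del_0h_{0\mu}$ from $Z=0$. Then $\|U(0)\|_{H^N}\le C_Nd_N$ for small $d_N$. Solve~\eqref{eq:sys} and define $\xi$ by $\del_\tau\xi=\ell\psi_0$. The first, third, and fifth equations propagate the relations~\eqref{eq:U}, so that~\eqref{eq:red} and~\eqref{eq:mat} hold. By~\eqref{eq:mat}, the tensor $T$ is divergence free. The Bianchi identity applied to~\eqref{eq:red} thus gives a linear homogeneous wave equation for $Z$. Initially $Z=0$, and~\eqref{eq:constraints} gives $\del_0Z=0$ (cf.~\cite[Chapter~14]{RinB}). Hence $Z=0$, and $(g,f)$ solves~\eqref{eq:EE}. We call a solution $U$ obtained in this way \emph{compatible}.

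\subsection{Geometric meaning of the unknowns}

\paragraph{A family of equilibria.}
For a small matrix $\Psi$, let $U_*(\Psi)$ be the vector with $\psi_{\rm sp}=\Psi$, with $h_{ij}=(\delta_i^A+\Psi_i^A)(\delta_j^A+\Psi_j^A)-\delta_{ij}$, and with all other components zero. On $\mathbb R^3$ it represents~\eqref{eq:FL} after a linear change of the spatial coordinates, and it satisfies the gauge condition. Therefore
\be\label{eq:equil}
G(U_*(\Psi))=0,\qquad \mathcal Z(U_*(\Psi))=0 .
\ee
For a compatible solution we put
\[
Y=U-U_*(\psi_{\rm sp}),\qquad \Nc(\tau)=\|U(\tau)\|_{L^\infty}+\ell\,\|\nabla U(\tau)\|_{L^\infty}.
\]
In particular $|Y|\le C|U|$.

\begin{lemma}[Comparison with the geometric quantities]\label{lem:geo}
For a compatible solution with $\Nc$ sufficiently small, one has pointwise
\[
c\,\ell|\nabla\psi|-C|U|\le\Dc\le C\big(|Y|+\ell|\nabla U|\big).
\]
\end{lemma}

\begin{proof}
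We use the frame $a^{-1}\del_\mu$. The components of $u$ in this frame and the rescaled Christoffel symbols $\ell\,\Gamma^\alpha_{\mu\nu}$ of $g$ are smooth functions of $U$, and $H^{-1}a^{-1}\del_\mu=(3/W(\Bt))^{1/2}\ell\,\del_\mu$. The Weyl tensor is conformally invariant, and $\ell^2\del_\mu\del_\nu h=\ell\del_\mu p_\nu-\beta\delta_\mu^0p_\nu$. We eliminate $\del_\tau U$ by~\eqref{eq:abs}. The four normalized tensors in~\eqref{eq:D} then have components $\mathcal T_0(U)+\mathcal T_1(U)\,\ell\nabla U$, with $\mathcal T_0,\mathcal T_1$ smooth. They vanish for the Friedmann solution, so $\mathcal T_0(U_*(\Psi))=0$. This gives the upper bound.

Since $\ell\nabla h=p_{\rm sp}$ and $\ell|\nabla U|\le1$, the spatial components of the second and third tensors equal
\[
\ell\,\del_i(\psi_A^B+\psi_B^A)\qquad\text{and}\qquad-\ell\,\del_i\psi_0^j,
\]
up to errors bounded by $C|U|$. Every second derivative of $\xi$ is a linear combination of first derivatives of its symmetrized gradient. The lower bound follows.
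\end{proof}

\section{Mode stability at low frequencies}\label{sec:3}

\subsection{The linearized equations}

By~\eqref{eq:wave}, \eqref{eq:mat}, and~\eqref{eq:Plin}, the linearized evolution equations are
\be\label{eq:lin}
\big(\del_\tau^2+(2-\beta)\del_\tau-\ell^2\Delta\big)h=\Lg,\qquad
(\del_\tau+2-2\beta)v=\ell\big(\dv\Cs e+\tfrac12\nabla h_{00}\big).
\ee
The linearized gauge condition $D\mathcal Z(0)U=0$ reads
\be\label{eq:lingauge}
\tfrac12\del_\tau(h_{00}+h_{ll})+2h_{00}=\ell\,\del_jh_{0j},\qquad
(\del_\tau+2)h_{0i}=\ell\,\del_jh_{ij}-\tfrac12\ell\,\del_i(h_{ll}-h_{00}).
\ee
The Fourier coefficient of frequency $k$ satisfies an autonomous equation in two cases: when $k=0$, and when $\beta=0$, since then $\ell=1$. In these cases we put
\[
L_k=DG(0)-ik_j\mathcal A^j(0),\qquad
\mathcal C_kU=\big(p_j-ik_jh,\ \Pi_k\psi_{\rm sp},\ D\mathcal Z(0)U\big).
\]
Here $\Pi_k$ projects each covector $(\psi_j^A)_j$ onto $k^\perp$, and $\Pi_0$ is the identity. An eigenvector of $L_k$ in $\ker\mathcal C_k$, with eigenvalue $s$, gives a solution of~\eqref{eq:lin}--\eqref{eq:lingauge} for which $U$ is proportional to $e^{s\tau+ik\cdot x}$. We then call $s$ a \emph{constrained eigenvalue}. We write $\Lambda=s(s+2-\beta)$. Since $\beta<2$,
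\be\label{eq:Lambda}
\re s\ge0\quad\Longrightarrow\quad\Lambda\notin(-\infty,0).
\ee

\subsection{The constrained spectrum}

\begin{proposition}[Homogeneous modes]\label{prop:zero}
Every constrained eigenvalue of $L_0$ has negative real part or equals $2\beta-2$.
\end{proposition}

\begin{proof}
Suppose that $\re s\ge0$ and $s\ne2\beta-2$. We have $p_{\rm sp}=0$, $\psi_{\rm sp}=0$, $p_0=sh$, and $h_{ij}=2e_{ij}$. The second equations in~\eqref{eq:lin} and~\eqref{eq:lingauge} give $v=0$ and $h_{0i}=0$, hence $\psi_0=0$. The trace-free spatial part of the metric equation is $\Lambda e^\circ=-4\gamma\Ss e^\circ$. Since $\Ss>0$, \eqref{eq:Lambda} gives $e^\circ=0$.

The first gauge condition is $(s+4)h_{00}+2s\tr e=0$. Thus $(h_{00},\tr e)=y\,(-2s,s+4)$ for some $y\in\mathbb C$. The spatial trace of the metric equation is
\[
\big(\Lambda+2\gamma(2-\beta)\big)\tr e-3\beta h_{00}=0,
\]
which factors as
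\[
y\,(s+4-2\beta)\big(s^2+(2+\beta)s+4\gamma\big)=0 .
\]
For $-1<\beta<2$ the three roots have negative real part. Hence $y=0$, and the eigenvector vanishes, a contradiction.
\end{proof}

When $\beta=0$, every wavelength keeps a fixed ratio to the Hubble radius, and all frequencies must be examined.

\begin{proposition}[Inhomogeneous modes for linear expansion]\label{prop:marg}
If $\beta=0$ and $k\ne0$, every constrained eigenvalue of $L_k$ has negative real part.
\end{proposition}

\begin{proof}
Here $\gamma=1$, $w=-1/3$, $\tr\Cs e=-\tr e$, and $S_{\min}>1/4$. Suppose that $\re s\ge0$.

{\bf 1.} \emph{An equation for the strain.} The $00$ equation is $(\Lambda+|k|^2+4)h_{00}=0$, so $h_{00}=0$. The other equations are
\be\label{eq:m1}
(\Lambda-\Delta)h_{0i}=-4v_i,\qquad(\Lambda-\Delta)h_{ij}=-4\big(\Cs e+(\tr e)I\big)_{ij},\qquad(s+2)v=\dv\Cs e .
\ee
Recall that $s\xi^i=h_{0i}-v_i$. The first gauge condition gives $\dv v=s\tr e$, hence
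\be\label{eq:m2}
\Lambda\tr e=\dv\dv\Cs e .
\ee
The second one gives $(\Lambda-\Delta)\xi=2\dv e-\nabla\tr e-\dv\Cs e$. Applying $\Lambda-\Delta$ to $e=\frac12(h_{ij})-\nabla\odot\xi$, we obtain
\be\label{eq:m3}
\Lambda e+\mathsf Re+2(\tr e)I+2\Cs e=\nabla\odot\dv\Cs e,\qquad
\mathsf Re:=-\Delta e+2\nabla\odot\dv e-\nabla^2\tr e .
\ee

{\bf 2.} \emph{The Hamiltonian constraint.} The trace of~\eqref{eq:m3}, together with~\eqref{eq:m2}, gives $\tr\mathsf Re=-4\tr e$. Choose the first axis along $k$. Let $e_\perp$ be the transverse $2\times2$ block of $e$, and put $r=\tr e_\perp$. Then $\mathsf Re=|k|^2\operatorname{diag}(r,e_\perp)$, and consequently
\[
\tr e=-\tfrac12|k|^2r,\qquad \mathsf Re+2(\tr e)I=|k|^2\operatorname{diag}(0,e_\perp-rI_2).
\]
The last matrix annihilates $k$. With $\Sigma=\mathsf Re+2(\tr e)I+2\Cs e$, equation~\eqref{eq:m3} therefore becomes $\Lambda e+\Sigma+\frac12k\odot(\Sigma k)=0$. Contracting with $\overline\Sigma$ gives
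\be\label{eq:m4}
\Lambda\;e:\overline\Sigma+|\Sigma|^2+\tfrac12|\Sigma k|^2=0 .
\ee

{\bf 3.} \emph{Positivity of the potential energy.} We have $|e_\perp|^2\ge\frac12|r|^2$. Also $e^\circ_{11}=-(1+|k|^2/3)r$, so that $|e^\circ|^2\ge\frac32|e^\circ_{11}|^2=\frac16(|k|^2+3)^2|r|^2$. Hence
\begin{align*}
e:\overline\Sigma&=|k|^2\big(|e_\perp|^2-|r|^2\big)-\tfrac16|k|^4|r|^2+4\,e^\circ:\Ss\overline{e^\circ}\\
&\ge(4S_{\min}-1)|e^\circ|^2+\tfrac12(|k|^2+3)|r|^2 .
\end{align*}
If $e\ne0$, this number is positive. Then $\Sigma\ne0$, and~\eqref{eq:m4} gives $\Lambda<0$, which contradicts~\eqref{eq:Lambda}. Thus $e=0$. Now~\eqref{eq:m1} gives $v=0$ and $h=0$. Finally $k\odot\xi=0$, so $\xi=0$ and the eigenvector vanishes.
\end{proof}

\subsection{Lyapunov norms}

The matrix $L_k$ may have growing modes that violate the gauge condition. We dispose of them by Hautus' detectability criterion~\cite{Hau}: \emph{if every eigenvalue of a matrix $L$ having an eigenvector in $\ker\mathcal C$ satisfies $\re s<\sigma$, then there is a matrix $\mathsf K$ such that all eigenvalues of $L-\mathsf K\mathcal C$ satisfy $\re s<\sigma$.}

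\begin{lemma}[Estimates for the low frequencies]\label{lem:low}
Let $k=0$ or $\beta=0$. There are a Hermitian norm $|\cdot|_k$ and a number $\sigma_k$, with $\sigma_k<0$ if $w\le0$ and $\sigma_0<3w$ if $w>0$, such that the following hold.
\begin{itemize}
\item[(i)] For every vector $X$, one has $\re\langle L_kX,X\rangle_k\le\sigma_k|X|_k^2+C_k|X|_k|\mathcal C_kX|$.
\item[(ii)] The Fourier coefficients of a compatible solution satisfy
\[
\frac d{d\tau}|\widehat U(k)|_k^2\le2\sigma_k|\widehat U(k)|_k^2+C_k\Nc^2|\widehat U(k)|_k .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $2\beta-2=3w-1$, Propositions~\ref{prop:zero} and~\ref{prop:marg} allow us to choose $\sigma_k$ as stated and larger than the real part of every constrained eigenvalue. Hautus' criterion provides $\mathsf K$. Lyapunov's theorem then provides a scalar product with $\re\langle(L_k-\mathsf K\mathcal C_k)X,X\rangle_k\le\sigma_k|X|_k^2$. This proves (i).

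By~\eqref{eq:abs}, we have $|\del_\tau\widehat U(k)-L_k\widehat U(k)|\le C\Nc^2$. The first two entries of $\mathcal C_k\widehat U(k)$ vanish by~\eqref{eq:U}. The third is bounded by $C\Nc^2$, because $\mathcal Z(U)=0$. Thus (ii) follows from (i).
\end{proof}

\section{Corrected energies at high frequencies}\label{sec:4}

\subsection{The basic energy identity}

We use the seminorms $\|U\|_m^2=\sum_{k\ne0}|k|^{2m}|\widehat U(k)|^2$. Thus $\|U\|_m=\|\nabla^mU\|_{L^2}$ for $m\ge1$, and $\|U\|_{m-1}\le C\|U\|_m$. For a smooth function $\Phi$ on $\overline{\mathcal U}$ and $m\ge1$, the Moser inequalities~\cite[Chapter~2]{Maj} give
\be\label{eq:moser}
\begin{gathered}
\|\Phi(U)\|_{m-1}\le C\|U\|_{m-1},\qquad
\|(\Phi(U)-\Phi(0))\nabla U\|_{m-1}\le C\|U\|_{L^\infty}\|U\|_m,\\
\|[\nabla^m,\Phi(U)]\nabla U\|_{L^2}\le C\|\nabla U\|_{L^\infty}\|U\|_m .
\end{gathered}
\ee
We differentiate the second form of~\eqref{eq:abs} and multiply by $\mathsf A^0(U)$. For every $m\ge0$ this yields
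\be\label{eq:diff}
\mathsf A^0\del_\tau\nabla^mU+\ell\,\mathsf A^j\del_j\nabla^mU=DF(0)\nabla^mU+R_m,\qquad
\|R_m\|_{L^2}\le C_m\Nc\,\|\nabla^mU\|_{L^2}.
\ee
In addition, $|\del_\tau\mathsf A^0|+\ell|\del_j\mathsf A^j|\le C\Nc$. Integration by parts gives the following estimate.

\begin{lemma}[A growth rate independent of the order]\label{lem:rough}
The energy $E_{\le N}=\sum_{m\le N}\int_\T\mathsf A^0(U)\nabla^mU\cdot\nabla^mU$ is equivalent to $\|U\|_{H^N}^2$ and satisfies
\[
\frac d{d\tau}E_{\le N}\le(C_0+C_N\Nc)\,E_{\le N}.
\]
The constant $C_0$ depends only on $DF(0)$ and on the lower bound for $\mathsf A^0$, and not on $N$.
\end{lemma}

\subsection{Decoupling of gravitational and elastic waves}

In~\eqref{eq:sys}, the coupling terms $\Lg$ and $\Le$ are as large as the damping terms and have no sign. They oscillate, however, because sound is slower than light.

Put $V=(p,\psi)$. Let $E_m^{\rm g}$ and $E_m^{\rm e}$ be the contributions of the blocks $p$ and $\psi$ to $\int_\T\mathsf A^0(U)\nabla^mU\cdot\nabla^mU$. For $m\ge1$ they are equivalent to $\|p\|_m^2$ and $\|\psi\|_m^2$. We also set
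\[
\Rc_m=\ell^{-1}\|V\|_{m-1}\|V\|_m .
\]

\begin{proposition}[The exact damping rate]\label{prop:high}
Let $\beta\ge0$ and $m\ge1$. For every compatible solution there are corrected energies $\widetilde E_m^{\rm g}$ and $\widetilde E_m^{\rm e}$ such that, for $\sharp\in\{{\rm g},{\rm e}\}$,
\be\label{eq:high}
|\widetilde E_m^\sharp-E_m^\sharp|\le C\Rc_m,\qquad
\Big|\frac d{d\tau}\widetilde E_m^\sharp+2(1-\beta)\widetilde E_m^\sharp\Big|\le C\big(\Nc\,\|V\|_m^2+\Rc_m\big).
\ee
The constant $C$ depends only on $m$, $W$, and $\T$.
\end{proposition}

\begin{proof}
{\bf 1.} \emph{The quadratic terms.} Compatibility gives $\|h\|_m=\ell^{-1}\|p_{\rm sp}\|_{m-1}$. Since $\ell\ge1$, it follows that $\|U\|_j\le C\|V\|_j$ for all $j\ge0$. We apply the energy identity to each block of~\eqref{eq:diff}. The linear terms containing $h$ contribute at most $C\|h\|_m\|V\|_m\le C\Rc_m$. Hence
\be\label{eq:h1}
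\frac d{d\tau}E_m^\sharp+2(1-\beta)E_m^\sharp=\sum_{k\ne0}|k|^{2m}q^\sharp(\widehat V(k))+O\big(\Nc\|V\|_m^2+\Rc_m\big),
\ee
where, by~\eqref{eq:sys}, the Hermitian forms $q^\sharp$ are
\begin{align*}
q^{\rm g}&=-2\big(|p_0|^2-|p_{\rm sp}|^2\big)+2\re\big(\overline{p_0}\cdot\Lg(0,\psi)\big),\\
q^{\rm e}&=-2(1-\beta)\big(|\psi_0|^2-\overline{\psi_i}\cdot M^{ij}(0)\psi_j\big)+2\re\big(\overline{\psi_0}\cdot\Le(0,p)\big).
\end{align*}

{\bf 2.} \emph{Absence of resonance.} Fix $k\ne0$. By~\eqref{eq:U}, $\widehat V(k)$ lies in the subspace $\mathcal K_k$ of vectors with $p_j=k_jP$ and $\psi_j=k_jX$ for some $P$ and $X$. The matrix $\mathcal A_k=k_j\mathcal A^j(0)$ is self-adjoint for the scalar product $\mathsf A^0(0)$. It acts on $\mathcal K_k$ by
\[
(p_0,P,\psi_0,X)\longmapsto-(|k|^2P,\ p_0,\ \Omega_k^2X,\ \psi_0),\qquad \Omega_k=\big(k_ik_jM^{ij}(0)\big)^{1/2}.
\]
Quadratic minors vanish on matrices of rank one, so $|\Omega_kb|^2=\Cs(b\odot k):(b\odot k)$ for real $b$. By~\eqref{eq:pos}, (H-4), and compactness of the unit sphere, the spectrum of $\Omega_k$ lies in $[c|k|,(1-c)|k|]$ with $c>0$ independent of $k$. The space $\mathcal K_k$ is the direct sum of the four invariant subspaces
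\[
\{\psi=0,\ p_0=\pm|k|P\},\qquad\{p=0,\ \psi_0=\pm\Omega_kX\}.
\]
Eigenvalues belonging to two different subspaces differ by at least $c|k|$. The essential point is that \emph{both forms $q^\sharp$ vanish identically on each of the four subspaces}.

Choose an $\mathsf A^0(0)$-orthonormal eigenbasis of $\mathcal K_k$ adapted to this decomposition, with eigenvalues $\omega_b$. In this basis $q^\sharp(V)=\sum q^\sharp_{bd}\overline{V_b}V_d$. By polarization, only pairs $b,d$ from different subspaces occur. We may therefore define
\[
\widetilde q_k^{\,\sharp}(V)=\sum\frac{i\,q^\sharp_{bd}}{\omega_b-\omega_d}\,\overline{V_b}V_d .
\]
This form is Hermitian and has norm at most $C/|k|$. Its derivative along the flow $\del_\tau V=-i\ell\mathcal A_kV$ is $-\ell q^\sharp(V)$.

{\bf 3.} \emph{The correction.} We set
\[
\widetilde E_m^\sharp=E_m^\sharp+\ell^{-1}\sum_{k\ne0}|k|^{2m}\,\widetilde q_k^{\,\sharp}(\widehat V(k)).
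\]
The first bound in~\eqref{eq:high} follows from the Cauchy--Schwarz inequality. By~\eqref{eq:abs} and~\eqref{eq:moser},
\[
\del_\tau\widehat V(k)=-i\ell\mathcal A_k\widehat V(k)+\widehat Q(k),\qquad
\|Q\|_{m-1}\le C\|V\|_{m-1}+C\ell\,\|U\|_{L^\infty}\|V\|_m .
\]
Here $\widehat Q(k)\in\mathcal K_k$, since the other two terms lie in $\mathcal K_k$. In the derivative of the correction, the term with $\mathcal A_k$ cancels the sum in~\eqref{eq:h1}. The term with $Q$ is bounded by
\[
C\ell^{-1}\|V\|_m\|Q\|_{m-1}\le C\big(\Rc_m+\Nc\|V\|_m^2\big).
\]
Differentiating $\ell^{-1}$, and replacing $E_m^\sharp$ by $\widetilde E_m^\sharp$ in the damping term, each cost $C\Rc_m$. This completes the proof of Proposition~\ref{prop:high}.
\end{proof}

\section{Proofs of stability and instability}\label{sec:5}

\subsection{Global existence and decay}

\begin{proposition}[Decay of compatible solutions]\label{prop:decay}
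Let $-1<w<0$. There are $N\ge3$ and $\lambda>0$, with $N=3$ if $\beta\ge0$, such that every compatible solution with $\|U(0)\|_{H^N}\le\eps$ and $\eps$ sufficiently small exists for all $\tau\ge0$ and satisfies
\be\label{eq:decay}
\|U\|_{L^\infty}\le C\eps,\qquad\|Y\|_{L^\infty}+\ell\,\|\nabla U\|_{L^\infty}\le C\eps\,e^{-\lambda\tau}.
\ee
\end{proposition}

\begin{proof}
We work on an interval $[0,\tau_*]$ on which $\Nc\le\delta_*$, where $\delta_*$ is a small constant. We prove~\eqref{eq:decay} there, with constants independent of $\tau_*$. For small $\eps$ this improves the bound on $\Nc$, and the continuation criterion gives global existence.

{\bf 1.} \emph{Accelerated expansion: $\beta<0$.} Choose $N\ge4$ such that $\theta=1/(N-2)$ satisfies $\theta(C_0+1)\le|\beta|$, and require $C_N\delta_*\le1$. Lemma~\ref{lem:rough} gives $\|U\|_{H^N}\le C\eps e^{(C_0+1)\tau/2}$. Put $\eta=\sup_{[0,\tau_*]}\|U\|_{L^\infty}$. Since $H^N\subset C^{N-2}$, interpolation yields
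\be\label{eq:a1}
\ell\,\|\nabla U\|_{L^\infty}\le C\ell\,\|U\|_{L^\infty}^{1-\theta}\|U\|_{H^N}^\theta\le C\eta^{1-\theta}\eps^\theta e^{-|\beta|\tau/2}.
\ee

We now argue at a fixed point $x$. By~\eqref{eq:equil} and Taylor's formula,
\[
|G(U)-L_0Y|+|\mathcal Z(U)-D\mathcal Z(0)Y|\le C|U||Y| .
\]
We also have $\mathcal Z(U)=0$, $p_{\rm sp}=\ell\nabla h$, and $\del_\tau\psi_{\rm sp}=\ell\nabla\psi_0$, while the $\psi_{\rm sp}$ component of $Y$ is zero. Therefore
\[
|\del_\tau Y-L_0Y|+|\mathcal C_0Y|\le C\big(|U||Y|+\ell|\nabla U|\big).
\]
For small $\delta_*$, Lemma~\ref{lem:low}(i) gives $\del_\tau|Y|_0^2\le\sigma_0|Y|_0^2+C\ell|\nabla U||Y|_0$, where $\sigma_0<0$. Fix $0<\lambda<\frac12\min(|\sigma_0|,|\beta|)$. Integrating this inequality and the equation for $\psi_{\rm sp}$, we obtain from~\eqref{eq:a1}
\be\label{eq:a2}
|\psi_{\rm sp}|+e^{\lambda\tau}|Y|\le C\big(\eps+\eta^{1-\theta}\eps^\theta\big).
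\ee
In particular $\eta\le C(\eps+\eta^{1-\theta}\eps^\theta)$, so $\eta\le C\eps$ by Young's inequality. Now~\eqref{eq:a1} and~\eqref{eq:a2} give~\eqref{eq:decay}.

{\bf 2.} \emph{Linear expansion: $\beta=0$.} For each $\eta>0$ there are $k_*$ and $C_\eta$ such that
\[
\Rc_3\le\eta\|V\|_3^2+C_\eta\sum_{|k|\le k_*}|\widehat U(k)|^2 .
\]
We take $\eta$ small, then $\Theta$ large, and set
\[
\Ec=\widetilde E_3^{\rm g}+\widetilde E_3^{\rm e}+\Theta\sum_{|k|\le k_*}|\widehat U(k)|_k^2 .
\]
The sum is finite and includes $k=0$, and all the corresponding $\sigma_k$ are negative. By Proposition~\ref{prop:high} and Lemma~\ref{lem:low}(ii), $\Ec$ is equivalent to $\|U\|_{H^3}^2$, so that $\Nc^2\le C\Ec$, and $d\Ec/d\tau\le(-c+C\Nc)\Ec$. For small $\delta_*$ this proves~\eqref{eq:decay}.

{\bf 3.} \emph{Decelerated expansion: $\beta>0$.} Now $\Rc_3\le C\ell^{-1}\|V\|_3^2$ and $\ell\to\infty$. Hence, for $\tau$ larger than some fixed $\tau_1$, the functional
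\be\label{eq:Edec}
\Ec=\ell^2\big(\widetilde E_3^{\rm g}+\widetilde E_3^{\rm e}\big)+|\widehat U(0)|_0^2
\ee
is equivalent to $\ell^2\|V\|_3^2+|\widehat U(0)|^2$. In particular $\Nc^2\le C\Ec$. Since $\beta-(1-\beta)=3w$, Proposition~\ref{prop:high} and Lemma~\ref{lem:low}(ii) give
\be\label{eq:Edec2}
\frac{d\Ec}{d\tau}\le\big(2\max(3w,\sigma_0)+C\ell^{-1}+C\Nc\big)\Ec .
\ee
On $[0,\tau_1]$, Lemma~\ref{lem:rough} gives $\|U\|_{H^3}\le C\eps$. The function $\ell^{-1}$ is integrable, and $\max(3w,\sigma_0)<0$. For small $\delta_*$ we again obtain~\eqref{eq:decay}.
\end{proof}

\subsection{The geometry of the development}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Proposition~\ref{prop:decay} gives a solution of~\eqref{eq:EE} on $\mathcal M_+$. Since $|h|\le C\eps$, causal curves satisfy $|dx/dx^0|\le2$. The slices are therefore Cauchy hypersurfaces, and $\tau\to\infty$ along every future-inextendible causal curve.

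{\bf 1.} \emph{Completeness.} We have
\[
\Gamma^0_{\mu\nu}=\Gt^0_{\mu\nu}+\ell^{-1}\big(2\delta_\mu^0\delta_\nu^0-\gt^{00}\gt_{\mu\nu}\big),\qquad \ell\,|\Gt^0_{\mu\nu}|\le C\eps .
\]
Along a future-directed causal geodesic, $\dot x^0>0$ and $\gt^{00}\,\gt(\dot x,\dot x)\le(\dot x^0)^2$. Since $\dot\tau=\ell^{-1}\dot x^0$, the geodesic equation gives $\ddot x^0\le-(1-C\eps)\dot\tau\,\dot x^0$. Thus $e^{(1-C\eps)\tau}\dot x^0=e^{(\gamma-C\eps)\tau}\dot\tau$ is nonincreasing. For $C\eps<\gamma$, it follows that $\dot\tau$ is bounded, so the affine parameter is unbounded.

{\bf 2.} \emph{Convergence.} The bound on $\Dc$ follows from Lemma~\ref{lem:geo} and~\eqref{eq:decay}. Since $|\psi|\le C\eps$, the map $\Phi(x^0,x)=(x^0,f(x^0,x))$ is a diffeomorphism of $\mathcal M_+$ whose differential is uniformly close to the identity, and $f=\mathring f\circ\Phi$. The components of
\[
a^{-2}(g-\Phi^*\mathring g)=\gt+dx^0\otimes dx^0-df^A\otimes df^A
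\]
are smooth functions of $U$ that vanish at each $U_*(\Psi)$. They are therefore bounded by $C|Y|$. Pushing the solution forward by $\Phi$ gives~\eqref{eq:main}. This completes the proof of Theorem~\ref{thm:stab}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
{\bf (i).} Both laws are isotropic, with $\gamma=1/2$ and $\gamma=1$, respectively. The spherical means of $|e^\circ\omega|^2$ and $(\omega\cdot e^\circ\omega)^2$ are $\frac13|e^\circ|^2$ and $\frac2{15}|e^\circ|^2$. Thus~\eqref{eq:SC} gives $\gamma c_\perp^2=2/5$ in both cases. As in~\cite{BCCM}, the pair $(c_\perp^2,c_\parallel^2)$ equals $(4/5,2/5)$ for walls and $(2/5,1/5)$ for strings.

{\bf (ii).} Put $\zeta=ze^{-2(\gamma_1-\gamma)\tau}$, so that the energy is $a^{-2\gamma}(W+\zeta W_1)(\Bt)$. We append $\zeta$ to $U$, with the equation $\del_\tau\zeta=-2(\gamma_1-\gamma)\zeta$, and we set $\zeta=0$ in $U_*(\Psi)$. The enlarged system has the form~\eqref{eq:abs} and reduces to~\eqref{eq:sys} at $\zeta=0$. Hence~\eqref{eq:equil} and Lemmas~\ref{lem:geo} and~\ref{lem:rough} remain valid. An eigenvector of the enlarged matrix $L_0$ with $\re s\ge0$ has $\zeta=0$, so Proposition~\ref{prop:zero} still holds. Since $\zeta$ is constant in space, it enters neither the seminorms $\|\cdot\|_m$ nor the linearized equations at frequencies $k\ne0$. Thus Lemma~\ref{lem:low} and Proposition~\ref{prop:high} hold as well. The proofs of Proposition~\ref{prop:decay} and Theorem~\ref{thm:stab} use only these facts.
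\end{proof}

\subsection{Nonnegative pressure}

\begin{proof}[Proof of Theorem~\ref{thm:inst}]
Here $1/2\le\beta<2$. Let $k$ be a large multiple of a fixed nonzero frequency of $\T$, and choose the first axis along $k$. We fix $k$ first, then $\delta$, and take $\eps\le\delta$ small. Constants $C_k$ may depend on $k$, while constants $C$ do not.

{\bf 1.} \emph{The initial data.} We take $\bar g=I$, $f_0=\mathrm{id}$, and $f_1=(\eps\cos(k\cdot x),0,0)$. Then $\Bs=I-f_1\otimes f_1$, and $T(\mathbf n,\mathbf n)-3$ vanishes to second order in $f_1$. The momentum $j_i=T(\mathbf n,\del_i)=2W_{iA}(\Bs)f_1^A$ is odd in $f_1$ and therefore has mean zero. We seek $K$ as a periodic function of $k\cdot x$, with $K_{22}=K_{33}$ and $K_{23}=0$. The constraints~\eqref{eq:constraints} become
\[
\begin{gathered}
-2\del_1K_{22}=j_1,\qquad\del_1K_{12}=j_2,\qquad\del_1K_{13}=j_3,\\
2K_{11}K_{22}+K_{22}^2-K_{12}^2-K_{13}^2=T(\mathbf n,\mathbf n).
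\end{gathered}
\]
We solve the first three equations with $K_{22}-1$, $K_{12}$, and $K_{13}$ of mean zero, and the last one for $K_{11}$. The data depend smoothly on $\eps$, so $d_N=O(\eps)$ for every $N$. Moreover $\|\nabla K\|_{L^\infty}\le C\eps+C_k\eps^2$. Initially $h=0$, and $p$ is a linear function of $K-I$. For large $|k|$ and small $\eps$, it follows that
\be\label{eq:i0}
\|p(0)\|_1\le\|\psi(0)\|_1=\eps|k|/\sqrt2 .
\ee

{\bf 2.} \emph{The upper bound.} By uniqueness, $U$ is invariant under all translations that preserve $e^{ik\cdot x}$. Its frequencies are thus multiples of $k$, and
\be\label{eq:i1}
\Rc_m\le(|k|\ell)^{-1}\|V\|_m^2 .
\ee
For large $|k|$, the functional~\eqref{eq:Edec} is therefore coercive and satisfies~\eqref{eq:Edec2} from $\tau=0$ on. Now $\max(3w,\sigma_0)=3w$. As long as $\Nc$ is small and $\mathcal I(\tau):=\int_0^\tau\Nc\le1$, we obtain
\be\label{eq:i2}
\Nc\le C_k\,\eps\,e^{3w\tau}.
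\ee
The definition of $\tau_\eps$ gives $\eps e^{3w\tau_\eps}=\eps+3w\delta$. For small $\delta$, a continuity argument shows that the solution exists on $[0,\tau_\eps]$ and satisfies there~\eqref{eq:i2} and $\Nc+\mathcal I\le C_k\delta$. This gives the bounds on $na^3=(\det\Bt)^{1/2}$ and, by Lemma~\ref{lem:geo}, the upper bound in~\eqref{eq:inst}.

{\bf 3.} \emph{Persistence of the elastic wave.} We use Proposition~\ref{prop:high} with $m=1$, together with~\eqref{eq:i1} and $\int_0^\infty\ell^{-1}d\tau\le2$. Adding the estimates for the two blocks and applying Gronwall's inequality, we find $e^{2(1-\beta)\tau}\|V\|_1^2\le C\|V(0)\|_1^2$. The estimate for the elastic block alone then gives
\[
\big|e^{2(1-\beta)\tau}E_1^{\rm e}(\tau)-E_1^{\rm e}(0)\big|\le C\big(\mathcal I+|k|^{-1}\big)\|V(0)\|_1^2 .
\]
By~\eqref{eq:i0}, the right-hand side is at most $\frac12E_1^{\rm e}(0)$ for large $|k|$ and small $\delta$. Consequently
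\be\label{eq:i3}
\ell\,\|\nabla\psi\|_{L^\infty}\ge\ell\,\|\psi\|_1\ge c\,\eps\,e^{3w\tau},\qquad0\le\tau\le\tau_\eps .
\ee

{\bf 4.} \emph{The lower bound.} Since $\sigma_0<3w\le6w$, Lemma~\ref{lem:low}(ii) and~\eqref{eq:i2} give $|\widehat U(0)|\le C_k(\eps e^{\sigma_0\tau}+\eps^2e^{6w\tau})$ for the spatial mean at time $\tau$. Also $\|U-\widehat U(0)\|_{L^\infty}\le C\ell^{-1}\Nc$. Hence
\[
\|U\|_{L^\infty}\le C_k\,\eps\,e^{3w\tau}\big(e^{-\beta\tau}+e^{-(3w-\sigma_0)\tau}+\delta\big).
\]
We reduce $\delta$ and choose $\tau_0$ large, both independently of $\eps$. For $\tau\ge\tau_0$, Lemma~\ref{lem:geo} and~\eqref{eq:i3} then give the lower bound in~\eqref{eq:inst}. Since $\tau_\eps\to\infty$ as $\eps\to0$, assertions (i) and (ii) follow by evaluating~\eqref{eq:inst} at $\tau=\tau_\eps$. This completes the proof of Theorem~\ref{thm:inst}.
\end{proof}

\end{document}
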